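\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\fI}{\mathfrak I}
\newcommand{\e}{\mathrm e}
\renewcommand{\d}{\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\vt}{\vartheta}

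\begin{document}
\title{The additivity principle for harmonic crystals with velocity flips}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\small
{\bf Abstract.} We study a harmonic crystal of side $N$ in dimension $d\ge1$, pinned or unpinned, whose velocities change sign at random times and which is held between two Langevin reservoirs at arbitrary temperatures $\vt_1,\vt_2$. We prove that its heat current obeys the additivity principle conjectured by Bodineau and Derrida. More precisely, if $N\to\infty$ and $t/N^2\to\infty$, the cumulant generating function of the heat supplied by the first reservoir is asymptotic to
$\kappa\,tN^{d-2}\arcsin^2\sqrt{\alpha(\vt_1-\vt_2+\alpha\vt_1\vt_2)}$
for $-1/\vt_2<\alpha<1/\vt_1$, where $\kappa$ is the conductivity. The current therefore satisfies a global large deviation principle, and its rate function is a minimum over time-independent temperature profiles. This covers deterministic initial data of bounded energy density, as well as the heat exchanged with the colder reservoir in the steady state. We also show that the transmission eigenvalues of the crystal follow Dorokhov's bimodal law, with superexponential concentration. The proofs rest on a matrix Riccati equation driven by the flips, whose solution is bounded uniformly in $N$.
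\end{quote}

\tableofcontents

\section{Introduction}

Harmonic lattices with an energy-conserving noise are among the few mechanical models for which Fourier's law can be derived. The simplest such noise reverses each velocity at Poisson times. Its ergodic and transport properties are studied in~\cite{FFL,BO}. The steady state has the same covariance as the crystal with self-consistent reservoirs~\cite{DVL,BKLL}, whose conductivity was computed in~\cite{BLL}. For the macroscopic temperature profile and the hydrodynamic limit, see~\cite{Si,KLO,KOS}. These theorems describe typical behavior. The subject of this paper is the probability of an atypical current.

Bodineau and Derrida~\cite{BD} conjectured that a diffusive system sustains an atypical current by adopting a time-independent profile. This is the {\sl additivity principle}. For a cube of side $N$ with constant conductivity $\kappa$, it predicts that the heat $Q_t$ transported during a long time $t$ is close to $jtN^{d-2}$ with probability $\approx\exp(-tN^{d-2}I(j))$, where
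\begin{equation}\label{BD}
I(j)=\inf\left\{\int_0^1\frac{(j+\kappa\vt'(u))^2}{4\kappa\vt(u)^2}\,\d u\ \Big|\ \vt\in C^1([0,1]),\ \vt>0,\ \vt(0)=\vt_1,\ \vt(1)=\vt_2\right\}.
\end{equation}
The Legendre transform of~\eqref{BD} is known in closed form~\cite{ILW}, and the extension to $d>1$ is discussed in~\cite{SD,ABDS}.

The principle is not always true. Bertini, De Sole, Gabrielli, Jona-Lasinio and Landim~\cite{BDGJL} pointed out that time-dependent profiles may be cheaper. They gave a convexity condition which excludes this and which covers the symmetric exclusion process. The mobility $\kappa\vt^2$ of a heat conductor violates their condition, and they showed that additivity then fails on a ring. Between two reservoirs, \eqref{BD} is supported by simulations~\cite{HG,SD}. A second obstacle is that the local energy has only some finite exponential moments, whereas the usual proofs of hydrodynamic large deviations need all of them; see~\cite{BGL,BKLL}. In a crystal with flips, moreover, the noise is degenerate and the current is not a gradient. To our knowledge, \eqref{BD} has not been proved for any lattice with Hamiltonian interactions and conservative noise.

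We prove it for the harmonic crystal with flips, in every dimension. The idea we start from is due to Jak\v si\'c, Pillet and Shirikyan~\cite{JPS}. For a fixed harmonic network without bulk noise, they remove the exponential weight of the heat by a Girsanov transformation built from a matrix Riccati equation, and they control its solution by comparison with multiples of the identity. Related results on fixed networks are in~\cite{KSD,DHP}. With flips the process is no longer Gaussian and frequencies no longer decouple, but the Riccati equation survives as a random evolution. We use it in four steps.

\medskip\noindent{\bf Step 1: Conditioning on the flips}

\smallskip\noindent
Given the flips, the generating function of the heat is expressed by a Riccati equation whose solution is bounded uniformly in $N$, in $t$ and in the flips. This disposes of large energies. The same function is a Fredholm determinant of a transmission operator, and it depends on $(\alpha,\vt_1,\vt_2)$ through one combination $z$. Conditional Gaussianity was used for other purposes in~\cite{BKLL,Si}, and the reduction to one parameter is familiar from the exclusion process~\cite{DDR}.

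\medskip\noindent{\bf Step 2: Local equilibrium for matrices}

\smallskip\noindent
A bounded matrix transported by the isolated crystal becomes, near the diagonal, a multiple of the identity. We prove this by an entropy argument in the spirit of~\cite{FFL}. The conclusion persists when the law of the flips is modified at an entropy cost $O(tN^{d-2})$.

\medskip\noindent{\bf Step 3: Solving the problem for small $z$}

\smallskip\noindent
Let $W$ be the solution of the Riccati equation, suitably shifted, and let $A$ be a matrix representing a macroscopic profile $a(u)$. The reservoirs change $\log\det(W+A)$ at exactly twice the rate we want to compute. If $(W+A)^{-1}$ is locally equal to $g(u)I$, the bulk changes it, formally, at the rate
$$
-2\kappa N^{d-2}\int_0^1(a'g'+a'^2g^2)\,\d u .
$$
For $a(u)=\e^{2\varphi u}$ with $\varphi$ small, an $H^{-1}$ estimate shows that $g=1/(2a)$, and this rate is $2\kappa\varphi^2N^{d-2}$. Spreading the counting parameter over the bulk is a device from mesoscopic physics~\cite{Na}. For noisy fermions, the corresponding self-averaging was studied at the physical level of rigor in~\cite{BJ,CRD}. On $H^{-1}$ estimates in hydrodynamics, see~\cite{CY}.

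\medskip\noindent{\bf Step 4: From small $z$ to all currents}

\smallskip\noindent
The transmission eigenvalues lie in $[0,1]$, so small values of $z$ determine their limiting distribution. It is the bimodal law predicted for disordered metals~\cite{Do,Na}. Since Step~3 holds for every law of the flips with entropy $O(tN^{d-2})$, we obtain all exponential moments, and hence the full rate function.

\medskip
Section~\ref{S-model} defines the model and Section~\ref{S-results} states the results. Section~\ref{S-ex} treats the steady state and the chain. The proofs occupy Section~\ref{S-proofs}, and two elementary facts are placed in the Appendix.

\section{The model}\label{S-model}

The oscillators are indexed by $\cI=\{1,\dots,N\}\times(\zz/N\zz)^{d-1}$. The sets $\{i_1=n\}$ are called layers. Layers $1$ and $N$ are the faces $\partial_1\cI$ and $\partial_2\cI$. For $k=1,\dots,d$ we set
$$
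\nabla_kf(i)=f(i+e_k)-f(i),\qquad \nabla^-_kf(i)=f(i)-f(i-e_k),\qquad\Delta_k=\nabla_k-\nabla_k^-,
$$
where a difference involving a site outside $\cI$ is zero. Let $\Delta=\sum_k\Delta_k$ and $V=\omega_0^2-\Delta$, with $\omega_0\ge0$. The Hamiltonian is
$$
H(p,q)=\tfrac12|p|^2+\tfrac12\,q\cdot Vq,\qquad p,q\in\rr^\cI .
$$
If $\omega_0=0$, we take $q$ modulo constants. The phase space $\Xi$ of points $x=(p,q)$ carries the Euclidean norm $|x|^2=2H(x)$.

Fix a flip rate $\lambda>0$, frictions $\gamma_1,\gamma_2>0$ and temperatures $\vt_1,\vt_2>0$. The dynamics is
\begin{equation}\label{SDE}
\begin{split}
\d q_i&=p_i\,\d t,\\
\d p_i&=-(Vq)_i\,\d t-2p_i(t-)\,\d n_i+\sum_{b=1}^2 1_{\partial_b\cI}(i)\bigl(-\gamma_bp_i\,\d t+\sqrt{2\gamma_b\vt_b}\,\d w_i\bigr).
\end{split}
\end{equation}
Here the $n_i$ are Poisson processes of rate $\lambda$ and the $w_i$ are Wiener processes, all independent. We write $\PP_\nu,\EE_\nu$ for the process with initial law $\nu$, and $\bP,\bE$ for the flips $n=(n_i)$ alone. The heat supplied by the first reservoir is
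\begin{equation}\label{heat}
Q_t=\sum_{i\in\partial_1\cI}\int_0^t\Bigl(\gamma_1(\vt_1-p_i^2)\,\d s+\sqrt{2\gamma_1\vt_1}\,p_i\,\d w_i\Bigr).
\end{equation}
The conductivity (compare~\cite{BLL,BKLL}) is
\begin{equation}\label{kappa}
\kappa=\frac1{2\lambda}\int_{[-\pi,\pi]^d}\frac{\sin^2\xi_1}{\omega_0^2+4\sum_k\sin^2(\xi_k/2)}\,\frac{\d\xi}{(2\pi)^d}.
\end{equation}

\section{Setup and main results}\label{S-results}

\noindent{\bf Notations and conventions.}
The Hamiltonian flow is $\dot x=\Omega x$. The operator $\Omega$ is antisymmetric and bounded uniformly in $N$. We denote by $R_i$ the reflection $p_i\mapsto-p_i$, by $\Gamma_b$ the orthogonal projection on the momenta of $\partial_b\cI$ multiplied by $\gamma_b$, and we set $\Gamma=\Gamma_1+\Gamma_2$. The operator, trace and Hilbert--Schmidt norms are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$, and $\{\cdot,\cdot\}$ is the anticommutator. Constants $C$ do not depend on $N$ or $t$. Whenever $N\to\infty$, the time $t=t_N$ is an arbitrary sequence with
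$$
t_N/N^2\to\infty,\qquad\text{and we set}\qquad v_N=t_NN^{d-2}.
$$
Thus $N^d=o(v_N)$. Finally,
$$
\fI=\,]-1/\vt_2,1/\vt_1[\,,\qquad z(\alpha)=\alpha(\vt_1-\vt_2+\alpha\vt_1\vt_2)=1-(1-\alpha\vt_1)(1+\alpha\vt_2).
$$
Note that $z<1$ on $\fI$.

\subsection{The Riccati equation and the transmission operator}

Fix $t$ and the flips in $[0,t]$, and put $\alpha_1=\alpha$, $\alpha_2=0$. Define symmetric matrices $X_s$, $0\le s\le t$, by $X_0=0$ and
\begin{equation}\label{Ric}
\dot X=\cR(X):=[X,\Omega]+\sum_b\Bigl(2\vt_b(X+\alpha_b)\Gamma_b(X+\alpha_b)-\{\Gamma_b,X+\alpha_b\}\Bigr),
\end{equation}
with the jump $X\mapsto R_iXR_i$ at time $s$ if site $i$ flips at time $t-s$. Set
\begin{equation}\label{c}
\log c_s=\int_0^s\sum_b\vt_b\tr\bigl(\Gamma_b(X_r+\alpha_b)\bigr)\,\d r .
\end{equation}

Next, for $f\in L^2([0,t],\rr^{\partial_1\cI})$, let $y$ solve~\eqref{SDE} with $y(0)=0$, $\vt_1=1$, $\vt_2=0$ and with $\d w_i$ replaced by $f_i\,\d s$. Let $p^f$ denote its momenta on $\partial_1\cI$. The {\sl transmission operator} $\cT_t$ is the symmetric operator defined by
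\begin{equation}\label{T}
(f,\cT_tf)=|y(t)|^2+2\int_0^ty\cdot\Gamma_2y\,\d s=\|f\|_{L^2}^2-\|f-\sqrt{2\gamma_1}\,p^f\|^2_{L^2}.
\end{equation}
The second equality is the energy balance. Thus $\cT_t$ measures the part of an incoming wave $f$ which is not reflected. By~\eqref{T} it is trace class and $0\le\cT_t\le I$.

\begin{proposition}\label{P-Ric}
Let $\vt_1>0$, $\vt_2\ge0$ and $\alpha\in\fI$, with the convention $1/0=\infty$.
\begin{enumerate}
\item[(1)] The solution of~\eqref{Ric} exists on $[0,t]$, and $\min(0,-\alpha)\le X_s\le\max(0,-\alpha)$.
\item[(2)] $\EE_x[\e^{\alpha Q_t}\,|\,n]=c_t\,\e^{\frac12x\cdot X_tx}$ for all $x\in\Xi$.
\item[(3)] $c_t\det(I-\vt_2X_t)^{-1/2}=\det(I-z(\alpha)\cT_t)^{-1/2}$.
\end{enumerate}
\end{proposition}

\subsection{The bimodal law}

\begin{theorem}\label{T-bimodal}
For every continuous function $h:[0,1]\to\rr$,
$$
\lim_{N\to\infty}\frac1{v_N}\log\bE\Bigl[\exp\Bigl(\tfrac12\tr\bigl(\cT_th(\cT_t)\bigr)\Bigr)\Bigr]=\kappa\int_0^1\frac{h(\tau)}{2\sqrt{1-\tau}}\,\d\tau .
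$$
\end{theorem}

\begin{remark}
The limit is linear in $h$. By Chebyshev's inequality, $\tr(\cT_th(\cT_t))/(2v_N)$ therefore converges to it in probability, and any fixed deviation has probability $o(\e^{-Cv_N})$ for every $C$. In this sense the eigenvalues of $\cT_t$ have the density $\kappa v_N/(\tau\sqrt{1-\tau})$, which is Dorokhov's law.
\end{remark}

\subsection{Large deviations of the heat}

We allow any sequence of initial laws $\nu_N$ with the following property.

\begin{quote}
{\bf Assumption (I)} {\sl For each $\beta\in\,]0,1/\vt_2[$ one has $\sup_NN^{-d}\log\nu_N(\e^{\beta H})<\infty$.}
\end{quote}

It holds for deterministic data with energy $O(N^d)$. It also holds for the steady state if $\vt_1\le\vt_2$ (Section~\ref{S-ness}). For $\alpha\in\fI$ set
\begin{equation}\label{e}
e(\alpha)=\kappa\arcsin^2\sqrt{z(\alpha)},
\end{equation}
which is to be read as $-\kappa\operatorname{arcsinh}^2\sqrt{-z(\alpha)}$ when $z(\alpha)<0$.

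\begin{theorem}\label{T-main}
Under Assumption (I) the following hold.
\begin{enumerate}
\item[(1)] For all $\alpha\in\fI$, $\ \lim_{N\to\infty}v_N^{-1}\log\EE_{\nu_N}[\e^{\alpha Q_t}]=e(\alpha)$.
\item[(2)] For fixed $N$ and $\alpha\in\fI$, the limit $e_N(\alpha)=\lim_{t\to\infty}t^{-1}\log\EE_{\nu_N}[\e^{\alpha Q_t}]$ exists, and $N^{2-d}e_N(\alpha)\to e(\alpha)$ as $N\to\infty$.
\item[(3)] Under $\PP_{\nu_N}$, the current $Q_t/v_N$ satisfies a large deviation principle on all of $\rr$, with speed $v_N$ and good rate function $I(j)=\sup_{\alpha\in\fI}(\alpha j-e(\alpha))$.
\item[(4)] This rate function is given by the Bodineau--Derrida formula~\eqref{BD}.
\end{enumerate}
\end{theorem}

\begin{remark}
Expanding the square in~\eqref{BD} gives the Gallavotti--Cohen relation $I(-j)-I(j)=(\vt_2^{-1}-\vt_1^{-1})j$ for all $j$. The rate function does not depend on $\gamma_1,\gamma_2$.
\end{remark}

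\section{Examples}\label{S-ex}

\subsection{The steady state}\label{S-ness}

Suppose that $\vt_1\le\vt_2$ and start the process at $0$. Given the flips, $x(t)$ is a centered Gaussian vector. Between flips its covariance solves $\dot M=[\Omega,M]-\{\Gamma,M\}+2\sum_b\vt_b\Gamma_b$, so $M\le\vt_2$ by Lemma~\ref{L-comp}. Hence $\EE_0[\e^{\beta H(x(t))}]\le(1-\beta\vt_2)^{-N^d}$, and time averaging yields an invariant measure with the same bound.

This measure is the only invariant one. Indeed, the momenta of a face are cyclic for $\Omega$ (see the proof of Lemma~\ref{L-bdry}), so $\|\e^{\Omega-\Gamma}\|<1$. Almost surely there are infinitely many unit intervals without flips. Two solutions driven by the same noise therefore approach each other.

Thus Theorem~\ref{T-main} applies in the steady state to the heat exchanged with the colder reservoir. If $\vt_1>\vt_2$, the same proof gives Parts~(1) and~(2) in the steady state for $|\alpha|<1/\vt_1$. For smaller $\alpha$ the initial energy may contribute, as it does in~\cite{JPS}, and we make no claim.

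\subsection{The chain}

For $d=1$ the integral~\eqref{kappa} equals
$$
\kappa=\frac1{2\lambda\bigl(2+\omega_0^2+\omega_0\sqrt{\omega_0^2+4}\bigr)} .
$$
The zero of $I$ is $e'(0)=\kappa(\vt_1-\vt_2)$, which is Fourier's law. The curvature of $I$ there is the inverse of $e''(0)=\frac23\kappa(\vt_1^2+\vt_1\vt_2+\vt_2^2)$. The unpinned chain has a second locally conserved quantity, the stretch. By Theorem~\ref{T-main}, it does not alter the form of $I$.

\section{Proofs}\label{S-proofs}

\subsection{Proof of Proposition~\ref{P-Ric}}

\paragraph{(1)} For a real number $y$,
$$
\cR(yI)=2\sum_b(y+\alpha_b)\bigl(\vt_b(y+\alpha_b)-1\bigr)\Gamma_b .
$$
This is $\le0$ for $y=\max(0,-\alpha)$ and $\ge0$ for $y=\min(0,-\alpha)$; compare~\cite[Proposition~5.5~(11)]{JPS}. The jumps preserve the spectrum of $X$. Lemma~\ref{L-comp} gives the bounds, and hence global existence.

\paragraph{(2)} Fix the flips. By It\^o's formula, \eqref{Ric} and~\eqref{c}, the process
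$$
s\mapsto c_{t-s}\exp\bigl(\alpha Q_s+\tfrac12x(s)\cdot X_{t-s}x(s)\bigr)
$$
does not jump, and is a constant multiple of the stochastic exponential of
$$
\sum_b\sum_{i\in\partial_b\cI}\sqrt{2\gamma_b\vt_b}\int_0^sp_i\bigl((X_{t-r}+\alpha_b)x(r)\bigr)\,\d w_i(r).
$$
The integrand is Gaussian with bounded mean and variance, so Novikov's condition holds on short intervals. The process is thus a martingale. Compare its means at $s=0$ and $s=t$.

\paragraph{(3)} Let $D_0=I$ and
$$
\dot D=\Bigl(-\Omega+\sum_b\Gamma_b\bigl(1-2\vt_b(X+\alpha_b)\bigr)\Bigr)D,
$$
with $D\mapsto R_iD$ at the jumps. Then $|\det D_t|=\e^{t\tr\Gamma}c_t^{-2}$. The left-hand side of~(3) therefore equals $\e^{t\tr\Gamma/2}|\det(D_t-\vt_2X_tD_t)|^{-1/2}$.

By~\eqref{Ric}, between jumps the column $(D,XD)$ solves the linear equation on $\Xi\otimes\rr^2$ with matrix
$$
-\Omega\otimes I+\sum_b\Gamma_b\otimes\Lambda_b,\qquad
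\Lambda_b=\begin{bmatrix}1-2\alpha_b\vt_b&-2\vt_b\\-2\alpha_b(1-\alpha_b\vt_b)&-1+2\alpha_b\vt_b\end{bmatrix}.
$$
One checks that
$$
\Lambda_b^2=I,\quad\tr\Lambda_b=0,\quad\tr(\Lambda_1\Lambda_2)=2-4z(\alpha),\quad
\tfrac12(I+\Lambda_2)=\begin{bmatrix}1\\0\end{bmatrix}\begin{bmatrix}1&-\vt_2\end{bmatrix}.
$$
Expand $D_t-\vt_2X_tD_t$ in a Dyson series in the $\Gamma_b\otimes\Lambda_b$. Each term is an operator independent of $(\alpha,\vt_1,\vt_2)$, multiplied by $\frac12\tr((I+\Lambda_2)\Lambda_{b_1}\cdots\Lambda_{b_m})$. A word in $\Lambda_1,\Lambda_2$ is conjugate either to one of the $\Lambda_b$ or to a power of $\Lambda_1\Lambda_2$, which has determinant $1$. Its trace is therefore a function of $z$. Hence the left-hand side of~(3) depends on $(\alpha,\vt_1,\vt_2)$ only through $z$.

We may thus take $\vt_1=1$, $\vt_2=0$ and $\alpha=z$. By Part~(2), the left-hand side is then $\EE_0[\e^{zQ_t}|n]$. In this case $Q_t=\frac12|x(t)|^2+\int_0^tx\cdot\Gamma_2x\,\d s$. By~\eqref{T}, its conditional law is that of $\frac12\sum_m\tau_m\zeta_m^2$, where the $\tau_m$ are the eigenvalues of $\cT_t$ and the $\zeta_m$ are independent standard Gaussian variables. This gives~(3).\hfill$\square$

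\subsection{Local observables}

We identify a linear function on $\Xi$ with the vector representing it. The inner product $(\psi,\psi')$ is then the covariance in the Gibbs state at temperature $1$. A symmetric matrix $M$ is identified with the function $\frac12x\cdot Mx$, whose mean in that state is $\frac12\tr M$. The product of two linear functions corresponds to $\psi\odot\psi'=\psi\psi'^*+\psi'\psi^*$.

We call $p_i$, $\omega_0q_i$ and $\nabla_kq(i)$ the {\sl basic observables at $i$}. The sum of all their squares is $2H$, which means that $\sum\psi\psi^*=I$. Set $u_i=(Vq)_i$. Then
\begin{equation}\label{pu}
\Omega p_i=u_i,\quad\Omega u_i=-(Vp)_i,\quad(p_i,p_j)=\delta_{ij},\quad(p_i,u_j)=0,\quad(u_i,u_j)=V_{ij}.
\end{equation}
A {\sl free propagator} is the orthogonal matrix which solves~\eqref{SDE} on a time interval, for given flips and without the reservoirs.

\begin{lemma}\label{L-local}
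\begin{enumerate}
\item[(1)] For each $\delta>0$ there is $r$ such that, for large $N$, every basic observable at $i$ lies within $\delta$ of a linear combination of the $p_j,u_j$ with $|j-i|\le r$. The coefficients are bounded. Away from the faces they depend only on $j-i$ and on the type of the observable.
\item[(2)] Let $U$ be a free propagator of duration at most $T$, and let $\psi$ be a combination of the $p_j,u_j$ with $|j-i|\le r_0$. Modifying the flips at distance more than $r$ from $i$ changes $U^*\psi$ by at most $\delta_r|\psi|$, where $\delta_r\to0$ as $r\to\infty$ for fixed $T$ and $r_0$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} (1) Consider a basic observable $w\cdot q$, and let $\bar V=\omega_0^2+4d$. The vector $w-(1-V/\bar V)^mw$ is $V$ applied to a vector supported within distance $m$ of $i$. It thus defines a combination of the $u_j$ of the required kind. The squared error is $w\cdot V^{-1}(1-V/\bar V)^{2m}w$. The normalized eigenvectors $\chi$ of $V$ are products of a cosine and plane waves. They satisfy $|w\cdot\chi|^2\le2N^{-d}V_\chi$, where $V_\chi$ is the eigenvalue. The squared error is therefore at most the Riemann sum $2N^{-d}\sum_\chi(1-V_\chi/\bar V)^{2m}$. It tends to $0$ when $N\to\infty$ and then $m\to\infty$.

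(2) Expand $U^*\psi$ in powers of $\Omega$. The term of order $m$ has norm at most $(\|\Omega\|T)^m|\psi|/m!$. By~\eqref{pu} it depends only on the flips within distance $r_0+m$ of $i$.\hfill$\square$

\medskip
Part~(1) holds in the infinite crystal as well. It follows that inner products of basic observables converge to their infinite-volume values {\sl in the bulk}, that is, when $N$ and the distance to the faces tend to infinity.

The isolated crystal acts on quadratic observables through the generator
$$
\cL M=[M,\Omega]+\lambda\sum_i\partial_iM,\qquad\partial_iM=R_iMR_i-M .
$$
Consider the local energy and current
$$
E_i=\tfrac12p_i^2+\tfrac12\omega_0^2q_i^2+\tfrac14\sum_k\bigl(\nabla_kq(i)^2+\nabla^-_kq(i)^2\bigr),\qquad
J^k_i=-\tfrac12(p_i+p_{i+e_k})\nabla_kq(i).
$$
To a function $f:\cI\to\rr$ we associate the matrix
\begin{equation}\label{bracket}
[f]=\sum_if(i)E_i+\frac1{2\lambda}\sum_{i,k}\nabla_kf(i)J^k_i .
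\end{equation}
The second sum is the usual fluctuation--dissipation corrector; see~\cite{BO,KLO}. Directly from the definition,
\begin{equation}\label{jump}
\partial_i[f]=p_i\odot \chi_i(f),\qquad \chi_i(f)=\frac1{2\lambda}\sum_k\bigl(\nabla_kf\,\nabla_kq+\nabla_k^-f\,\nabla^-_kq\bigr)(i),
\end{equation}
and the corrector equals $-\frac12\sum_i\partial_i[f]$. The first sum in~\eqref{bracket} has the form $\sum f_\psi\psi\psi^*$, where $\psi$ runs over the basic observables and $f_\psi$ is a value of $f$ or a mean of two values. Hence
\begin{equation}\label{norms}
\|[f]\|\le\|f\|_\infty+C\|\nabla f\|_\infty,\qquad\|[f]\|_2^2\le C\sum_if(i)^2,\qquad(p_i,[f]p_i)=f(i).
\end{equation}

\begin{lemma}\label{L-FD}
There are quadratic functions $F^k_i$ and $F_i^{kl}$ of the basic observables near $i$ such that
\begin{equation}\label{FD}
\cL[f]=\sum_{i,k}\Delta_kf(i)F^k_i+\sum_i\sum_{k\ne l}\nabla_k\nabla_lf(i)F^{kl}_i .
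\end{equation}
Moreover $\tr F^{kl}_i=0$, and $\tr F^1_i$ does not depend on $i$. In the bulk, $\tr F^k_i\to2\kappa$ and $\tr E_i\to2$.
\end{lemma}

\noindent{\bf Proof.} Set
\begin{align*}
4\lambda F^k_i&=p_i^2-\omega_0^2q_i^2+\nabla_kq(i)\nabla_k^-q(i)-\tfrac12\sum_{l\ne k}\bigl(\nabla_lq(i)^2+\nabla^-_lq(i)^2\bigr),\\
8\lambda F^{kl}_i&=\bigl(\nabla_kq(i)+\nabla_kq(i+e_l)\bigr)\bigl(\nabla_lq(i)+\nabla_lq(i+e_k)\bigr),
\end{align*}
with $F_i^{kl}=0$ if the plaquette is not contained in $\cI$. Along the Hamiltonian flow, the derivative of $\sum fE$ is $\sum\nabla_kf\,J^k$, and on each edge
\begin{equation}\label{Jdot}
\dot J^k_i=-2\lambda\Bigl(F^k_{i+e_k}-F^k_i+\sum_{l\ne k}(F_i^{kl}-F^{kl}_{i-e_l})\Bigr).
\end{equation}
To check the transverse terms, put $r=\nabla_kq$ and $s=q+q(\cdot+e_k)$, and use
$$
r\Delta_ls(i)=4\lambda(F^{kl}_i-F^{kl}_{i-e_l})-\tfrac12(\nabla_lr\nabla_ls+\nabla_l^-r\nabla_l^-s)(i),\qquad\nabla_lr\nabla_ls=\nabla_k\bigl((\nabla_lq)^2\bigr).
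$$
The flip part of $\cL$ annihilates $E_i$ and multiplies $J_i^k$ by $-2\lambda$. Summation by parts gives~\eqref{FD}.

One of the directions $k,l$ is periodic, and a reflection in that direction changes the sign of $F_i^{kl}$. So $\tr F^{kl}_i=0$. Taking the Gibbs mean of~\eqref{Jdot} then shows that $\tr F^1_i$ is constant. In the infinite crystal the mean of $\omega_0^2q_i^2+\sum_l\nabla_lq(i)^2$ is $1$. Therefore $E_i$ has mean $1$, and $4\lambda F_i^k$ has the same mean as $\frac12(q_{i+e_k}-q_{i-e_k})^2$. Finally, by~\eqref{kappa},
\begin{equation}\label{cov}
(q_{i+e_k}-q_{i-e_k},\,q_{i+e_l}-q_{i-e_l})=8\lambda\kappa\,\delta_{kl}
\end{equation}
in the infinite crystal.\hfill$\square$

\medskip
We write $\Av g=N^{-d}\sum_ig(i)$, and denote by $\cI^\circ$ the union of the layers $3,\dots,N-2$. A function $f=f_N$ is {\sl slowly varying} if $|f|+N|\nabla f|\le C$. It is {\sl regular} if, in addition, it is constant on the first two layers and on the last two layers, and
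$$
\sum_k\Av\bigl(1_{\cI^\circ}|N^2\Delta_kf|^2\bigr)+\sum_{k\ne l}\Av|N^2\nabla_k\nabla_lf|^2\le C .
$$
Outside $\cI^\circ$, the only non-zero $\Delta_kf$ is then $\Delta_1f=O(1/N)$, on the layers $2$ and $N-1$. The following properties hold uniformly for given constants $C$.

\begin{lemma}\label{L-reg}
\begin{enumerate}
\item[(1)] Let $f$ be slowly varying. Then $\|U[f]U^*-[f]\|\le C(1+T)/N$ for every free propagator of duration at most $T$. Moreover $|([f]-f(i))\psi|\to0$, uniformly in $i$, for basic observables $\psi$ within a fixed distance of $i$.
\item[(2)] Let $f,g$ be regular, and let $f_b$ be the value of $f$ on $\partial_b\cI$. Then $[f]\Gamma_b=f_b\Gamma_b$, $\|\partial_i[f]\|_1\le C/N$, $\|\cL[f]\|_1\le CN^{d-2}$, and
$$
N^2\Av\bigl|\lambda\tr(\partial_i[f]\,\partial_i[g])-4\kappa\,\nabla f(i)\cdot\nabla g(i)\bigr|\to0 .
$$
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} (1) The corrector has norm $O(1/N)$. The matrix $\sum fE$ commutes with the $R_i$, and its commutator with $\Omega$ is $2\lambda$ times the corrector. This proves the first claim. The vectors $p_j,u_j$ are orthogonal to all basic observables except those adjacent to $j$. So $([f]-f(j))p_j$ and $([f]-f(j))u_j$ are $O(1/N)$, and Lemma~\ref{L-local}~(1) gives the second claim.

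(2) The first three claims follow from~\eqref{jump} and~\eqref{FD}, since $\chi_i(f)=0$ on the faces. For the last one, $\tr(\partial_i[f]\partial_i[g])=2(\chi_i(f),\chi_i(g))$. Replace $\nabla_k^-f$ and $\nabla_k^-g$ by $\nabla_kf$ and $\nabla_kg$, which is negligible on average, and use~\eqref{cov}.\hfill$\square$

\subsection{Local equilibrium in the isolated crystal}

Let $\cV$ be the space of finite linear combinations of the $p_j,u_j$, $j\in\zz^d$, with the structure~\eqref{pu}. For $\psi\in\cV$ we denote by $\psi_i\in\Xi$ its translate by $i$. In averages over $i$ we omit the boundedly many layers for which this translate comes close to a face.

\begin{lemma}\label{L-iso}
Let $U_s$ be the free propagator on $[0,s]$ with Poisson flips, and let $Z_s=U_sZU_s^*$ with $Z$ symmetric. For $\psi,\psi'\in\cV$,
$$
\lim_{T\to\infty}\limsup_{N\to\infty}\sup_{\|Z\|\le1}\frac1T\int_0^T\bE\Av\bigl|(\psi_i,Z_s\psi'_i)-(\psi,\psi')(p_i,Z_sp_i)\bigr|^2\d s=0 .
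$$
\end{lemma}

\noindent{\bf Proof.} Take any sequence of triples $(T,N,Z)$ with $T,N\to\infty$. It suffices to find a subsequence along which the expression tends to $0$. Replacing $Z$ by $I+Z/2$, we may assume that $\frac12\le Z\le\frac32$. Regard $\langle\psi|\psi'\rangle=(\psi_i,Z_s\psi_i')$ as a random variable, with $i$ and $s$ uniformly distributed. Pass to a subsequence along which all second moments of these variables converge, and let $\|\cdot\|_*$ be the limiting $L^2$ seminorm. Then $\Pi(\psi)=\|\langle\psi|\psi\rangle\|_*^2$ is a quartic form on $\cV$.

{\sl Invariance under the flips and the flow.} Let $x_0$ be a centered Gaussian vector with covariance $Z$, independent of the flips, and let $x_s=U_sx_0$. Then $\EE(\psi_i,x_s)^4=3\bE(\psi_i,Z_s\psi_i)^2$, and the eighth moments of $(\psi_i,x_s)$ are bounded. Let $\phi_s$ be the density of $x_s$ with respect to the standard Gaussian measure. Its relative entropy is at most $CN^d$ at $s=0$. It is conserved by the flow, and the flips decrease it at the rate
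$$
\frac\lambda2\sum_j\int(\phi_s\circ R_j-\phi_s)\log\frac{\phi_s\circ R_j}{\phi_s}\ \ge\ 2\lambda\sum_j\eta_j(s)^2,\qquad\eta_j(s)=\bigl\|\sqrt{\phi_s\circ R_j}-\sqrt{\phi_s}\bigr\|_{L^2}.
$$
The average of $\eta_j(s)^2$ over $j$ and $s$ is thus $O(1/T)$. By the Cauchy--Schwarz inequality, $|\EE(R_j\psi_i,x_s)^4-\EE(\psi_i,x_s)^4|\le C\eta_j(s)$. Hence $\Pi\circ R_j=\Pi$ for all $j\in\zz^d$.

The time average of $\frac{\d}{\d s}\EE(\psi_i,x_s)^4$ is also $O(1/T)$. This derivative contains finitely many flip terms, and they vanish in the limit by what we just proved. Therefore $\Pi'(\psi)\,\Omega\psi=0$.

{\sl Invariance under rotations.} The antisymmetric maps $M:\cV\to\cV$ with $\Pi'(\psi)M\psi\equiv0$ form a Lie algebra. It contains $\Omega$ and is stable under conjugation by the $R_j$. Write $\psi\wedge\psi'=\psi\psi'^*-\psi'\psi^*$. The algebra contains $\Omega-R_j\Omega R_j=2u_j\wedge p_j$. For neighbors $i,j$ we have $(u_i,u_j)=-1$, so $[u_i\wedge p_i,u_j\wedge p_j]=\pm p_i\wedge p_j$. Further brackets give all $p_i\wedge p_j$, then all $p_i\wedge u_j$, and then all $u_i\wedge u_j$. It follows that $\Pi(\psi)=c|\psi|^4$ for some constant $c$.

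{\sl Conclusion.} Let $\psi,\psi'$ be orthonormal. Comparing coefficients in $\Pi(y\psi+y'\psi')=c(y^2+y'^2)^2$ gives
$$
\|\langle\psi|\psi\rangle-\langle\psi'|\psi'\rangle\|_*=2\|\langle\psi|\psi'\rangle\|_* .
$$
Take $\psi'=p_j$ with $|j|\to\infty$. The right-hand side tends to $0$, since $\sum_j\|\langle\psi|p_j\rangle\|_*^2\le9/4$ by Bessel's inequality. This applies to every unit vector $\psi$, including $p_0$. Hence $\|\langle\psi|\psi\rangle-\langle p_0|p_0\rangle\|_*=0$, and polarization ends the proof.\hfill$\square$

\subsection{The Riccati process for small $z$}

Call a sequence $\widehat\bP=\widehat\bP_N$ of laws of the flips in $[0,t]$ {\sl admissible} if
$$
\Ent(\widehat\bP|\bP):=\widehat\bE\log\frac{\d\widehat\bP}{\d\bP}\le C_0v_N
$$
for some constant $C_0$. In this subsection we fix such a sequence and choose the parameters
\begin{equation}\label{param}
a_1=1,\qquad a_2=\e^{2\varphi},\qquad\vt_b=\frac1{2a_b},\qquad\alpha=a_1-a_2,
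\end{equation}
where $0<\varphi\le1$. Then $\alpha\in\fI$ and $z(\alpha)=-\sinh^2\varphi$. Our aim is the following result.

\begin{proposition}\label{P-key}
There is $\varphi_0>0$ such that, for $\varphi\le\varphi_0$ and every admissible sequence,
$$
\lim_{N\to\infty}v_N^{-1}\,\widehat\bE\log c_t=-\kappa\varphi^2 .
$$
\end{proposition}

\subsubsection{A change of variables}

Let $\theta$ reverse all momenta, and set $W_s=\theta(a_2-X_s)\theta$. Then $a_1\le W\le a_2$. Since $\theta\Omega\theta=-\Omega$, Eq.~\eqref{Ric} becomes
$$
\dot W=[\Omega,W]+\sum_b\bigl(a_b\Gamma_b-a_b^{-1}W\Gamma_bW\bigr),
$$
with jumps $W\mapsto R_iWR_i$. The jump times are the time-reversed flips, which are again Poisson under $\bP$. From now on, ``flips'' refers to these jumps, and $(\cF_s)$ is their filtration.

Let $a(i)=\e^{2\varphi u}$, where $u$ is $(i_1-2)/(N-3)$ truncated to $[0,1]$. Both $a$ and $1/a$ are regular. Define
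$$
A=[a],\qquad B=[1/(2a)],\qquad G=(W+A)^{-1},\qquad Y=G-B,
$$
$$
g(i)=(p_i,Gp_i),\qquad\rho(i)=(p_i,Yp_i)=g(i)-\frac1{2a(i)} .
$$
For large $N$ we have $A\ge\frac12$ and $\|G\|\le1$. By Lemma~\ref{L-reg}~(2),
$$
(W+a_b)\Gamma_b=G^{-1}\Gamma_b,\qquad(a_b-W)\Gamma_b=2a_bG^{-1}Y\Gamma_b .
$$
It follows that
\begin{equation}\label{W}
\dot W=[\Omega,W]+G^{-1}\{\Gamma,Y\}G^{-1},\qquad\frac{\d}{\d s}\log c_s=\tr(G^{-1}Y\Gamma).
\end{equation}

Under $\bP$, the process $W$ is Markov. We write its generator as $\cG=\cG_0+\cG_1$, where $\cG_1$ comes from the term containing $\Gamma$. By~\eqref{W},
\begin{equation}\label{G1}
\cG_1Y=-\{\Gamma,Y\},\qquad\cG_1\log\det(W+A)=2\frac{\d}{\d s}\log c_s .
\end{equation}
To compute $\cG_0$, suppose that $\Phi(W)=\Psi(W;M)$, where $M$ is a tuple of fixed matrices and $\Psi$ is invariant under simultaneous orthogonal conjugation of its arguments. The motion can then be transferred from $W$ to $M$. With $\Psi'$ the derivative in $M$,
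\begin{equation}\label{G0}
\begin{split}
\partial_i\Phi&:=\Phi(R_iWR_i)-\Phi(W)=\Psi(W;M+\partial_iM)-\Psi(W;M),\\
\cG_0\Phi&=\Psi'\cdot\cL M+\lambda\sum_i\bigl(\partial_i\Phi-\Psi'\cdot\partial_iM\bigr).
\end{split}
\end{equation}
We first apply this to
$$
\Phi_0=\log\det(W+A),\qquad\Phi_1=\tr Y^2,
$$
with $M=(A,B)$. Their first and second derivatives in $M$ are bounded with respect to the trace norm. So Lemma~\ref{L-reg}~(2) gives, for both of them,
\begin{equation}\label{apriori}
|\Phi|\le CN^d,\qquad|\partial_i\Phi|\le C/N,\qquad|\cG_0\Phi|\le CN^{d-2}.
\end{equation}

\subsubsection{Consequences of the entropy bound}

For a process $\zeta_s$ we set $\langle\zeta\rangle=t^{-1}\int_0^t\widehat\bE\,\zeta_s\,\d s$. We write $\zeta\simeq\zeta'$ if $\langle|\zeta-\zeta'|\rangle\to0$.

\begin{lemma}\label{L-ent}
\begin{enumerate}
\item[(1)] If $|\Phi|\le CN^d$ and $|\partial_i\Phi|\le C/N$, then $N^{2-d}\langle\cG\Phi\rangle$ is bounded. If moreover $\Av|N\partial_i\Phi|^2\simeq0$, then $N^{2-d}\langle\cG\Phi\rangle\to0$.
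\item[(2)] Fix $T$ and $r$. For $s\le t-T$, consider the conditional law under $\widehat\bP$, given $\cF_s$, of the flips in $\{|j-i|\le r\}\times\,]s,s+T]$. Let $\epsilon_i(s)$ be its total variation distance to the Poisson law, and let $\epsilon_i(s)=0$ for $s>t-T$. Then $\langle\sum_i\epsilon_i^2\rangle\le CN^{d-2}$. In particular, the average of $\langle\epsilon_i\rangle$ over $\cI$, or over a face, tends to $0$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} (1) Let $\mathcal M=\Phi(W_t)-\Phi(W_0)-\int_0^t\cG\Phi\,\d s$ be the compensated sum of the jumps of $\Phi$. Fix $\sigma>0$. We use the exponential martingale of the Poisson processes and the bound $\e^y-1-y\le y^2$ for $|y|\le1$. For large $N$ they give
\begin{equation}\label{expmart}
\bE\exp\Bigl(\pm\sigma\mathcal M-\lambda\sigma^2\int_0^t\sum_i|\partial_i\Phi|^2\d s\Bigr)\le1 .
\end{equation}
The entropy inequality yields $|\widehat\bE\mathcal M|/v_N\le C_0/\sigma+\lambda\sigma\langle\Av|N\partial_i\Phi|^2\rangle$. Since $\Phi=o(v_N)$ and $\sigma$ is arbitrary, both claims follow.

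(2) Let $\mathcal E(s)$ be the relative entropy of the restrictions to $\cF_s$. The mean conditional entropy of all the flips in $]s,s+T]$ is $\mathcal E(s+T)-\mathcal E(s)$. Its integral over $s$ is at most $TC_0v_N$. Entropy relative to a product measure is superadditive over disjoint sets of sites, and the balls of radius $r$ split into boundedly many families of disjoint balls. Pinsker's inequality gives the claim.\hfill$\square$

\medskip
Let $Z$ be one of $G$, $Y$ and $G[f]G$, with $f$ deterministic and slowly varying. Let $U$ be the free propagator on $[s,s+s']$, where $s'\le T$. By~\eqref{W}, Lemma~\ref{L-reg}~(1) and the resolvent identity,
\begin{equation}\label{slow}
\|Z_{s+s'}-UZ_sU^*\|_2\le C\int_s^{s+s'}\|Y_r\Gamma\|_2\,\d r+C(1+T)N^{d/2-1}.
\end{equation}

\begin{lemma}\label{L-block}
Let $Z$ be $G$, $Y$ or $G[f]G$, where $f=f_s$ may be random and is slowly varying with a deterministic constant. Let $\psi_i,\psi'_i$ be the translates by $i$ of two fixed basic observables. Then
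$$
\Av\bigl|(\psi_i,Z\psi_i')-(\psi_i,\psi_i')(p_i,Zp_i)\bigr|^2\simeq0 .
$$
\end{lemma}

\noindent{\bf Proof.} By Lemma~\ref{L-local}~(1) we may replace $\psi,\psi'$ by elements of $\cV$. For each $\delta>0$, the slowly varying functions with a given constant have a $\delta$-net in the supremum norm whose size is bounded in $N$. By~\eqref{norms} it therefore suffices to treat a deterministic, time-independent $f$.

Fix $T$. Up to $O(T/t)$, we may evaluate the expression at time $s+s'$ and average over $s'\in[0,T]$. The right-hand side of~\eqref{slow} is $O(N^{(d-1)/2})$, and $\sum_i|(\psi_i,M\psi_i')|^2\le C\|M\|_2^2$ for every matrix $M$. So we may replace $Z_{s+s'}$ by $UZ_sU^*$.

By Lemma~\ref{L-local}~(2), up to $O(\delta_r)$ the $i$-th term is then a bounded function of $Z_s$ and of the flips in $\{|j-i|\le r\}\times\,]s,s+T]$. By Lemma~\ref{L-ent}~(2) we may take these flips to be Poisson and independent of $\cF_s$. Let $N\to\infty$, then $r\to\infty$, then $T\to\infty$, and apply Lemma~\ref{L-iso}.\hfill$\square$

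\medskip
Lemma~\ref{L-block} says nothing about a single layer. Near the faces we use the friction instead.

\begin{lemma}\label{L-bdry}
Let $\psi$ be a basic observable at a fixed distance from a face. Then $N^{1-d}\sum|Y\psi|^2\simeq0$, where the sum runs over the translates of $\psi$ parallel to the face.
\end{lemma}

\noindent{\bf Proof.} By~\eqref{G1}, $\cG_1\Phi_1=-4\tr(\Gamma Y^2)$. So~\eqref{apriori} and Lemma~\ref{L-ent}~(1) give $\langle\|Y\Gamma\|_2^2\rangle\le CN^{d-2}$. Inserting this in~\eqref{slow} with $T=1$, we obtain
$$
N^{1-d}\sum_{i\in\partial_b\cI}\int_0^1|Y_sU^*p_i|^2\,\d s'\simeq0 .
$$
The variable $\zeta_i=|Y_s\e^{-s'\Omega}p_i|$ is bounded and $\cF_s$-measurable. If no site within distance $r$ of $i$ flips during $]s,s+1]$, then $(\zeta_i-C\delta_r)_+\le|Y_sU^*p_i|$ by Lemma~\ref{L-local}~(2). This event has conditional probability at least $\exp(-\lambda(2r+1)^d)-\epsilon_i(s)$. Using Lemma~\ref{L-ent}~(2) and then letting $r\to\infty$, we get
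$$
N^{1-d}\sum_{i\in\partial_b\cI}\int_0^1|Y\e^{-s'\Omega}p_i|^2\,\d s'\simeq0 .
$$
Each derivative of $s'\mapsto Y\e^{-s'\Omega}p_i$ is bounded uniformly in $N$. By interpolation, $N^{1-d}\sum_{i\in\partial_b\cI}|Y\Omega^mp_i|^2\simeq0$ for every $m$.

Now $\Omega^2p_j=-(Vp)_j$ involves exactly one site of the next layer, and $\Omega p_j=u_j$. By induction on the layer, each $p_j$ and $u_j$ at a fixed distance from the face is a fixed finite combination of the $\Omega^mp_i$, $i\in\partial_b\cI$. Lemma~\ref{L-local}~(1) concludes the proof.\hfill$\square$

\medskip
We combine the last two lemmas as follows. Let $f$ be regular, possibly random, and set $K=G[f]G$ and $k(i)=(p_i,Kp_i)$. We claim that
\begin{align}
N^{2-d}\tr(G\,\cL[f])&\simeq2\kappa\varphi\Av(a^{-1}N\nabla_1f)+2\kappa\Av(1_{\cI^\circ}\rho\,N^2\Delta f),\label{r1}\\
N^{2-d}\tr(K\,\cL A)&\simeq8\kappa\varphi^2\Av(ak),\label{r2}\\
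N^{2-d}\lambda\sum_i\tr(G\,\partial_iA\,G\,\partial_i[f])&\simeq8\kappa\varphi\Av(ag^2N\nabla_1f),\label{r3}\\
N^{2-d}\lambda\sum_i\tr(K\,\partial_iA\,G\,\partial_iA)&\simeq16\kappa\varphi^2\Av(a^2gk).\label{r4}
\end{align}
Note first that $N\nabla_1a=2\varphi a+O(1/N)$ and $N^2\Delta a=4\varphi^2a+O(1/N)$ on $\cI^\circ$.

For~\eqref{r1}, insert~\eqref{FD}. By Lemmas~\ref{L-FD} and~\ref{L-block} and the Cauchy--Schwarz inequality, we may replace $\tr(GF_i^{kl})$ by $0$, and $\tr(GF^k_i)$ by $2\kappa g(i)$ for $i\in\cI^\circ$. There remain the terms $\Delta_1f(i)\tr(GF_i^1)$ on the layers $2$ and $N-1$, each of which has weight $O(N^{1-d})$. There $G\psi=Y\psi+B\psi$ may be replaced by $\psi/(2a(i))$, by Lemmas~\ref{L-bdry} and~\ref{L-reg}~(1). So $\tr(GF_i^1)$ may be replaced by $\kappa/a(i)$. We obtain $\kappa\Av(a^{-1}N^2\Delta f)+2\kappa\Av(1_{\cI^\circ}\rho N^2\Delta f)$, and summation by parts gives~\eqref{r1}.

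We need~\eqref{r2} only when $f$ vanishes on the faces, and we assert it only in that case. The proof is the same. The boundary terms disappear, because $(G\psi,[f]G\psi')$ may be replaced by $f(i)(\psi,\psi')/(2a(i))^2=0$.

By~\eqref{jump}, the traces in~\eqref{r3} and~\eqref{r4} are sums of products of two local matrix elements, with coefficients $O(N^{-2})$. Lemma~\ref{L-block} replaces $G$ and $K$ by $g(i)I$ and $k(i)I$, and Lemma~\ref{L-reg}~(2) gives both formulas.

\subsubsection{The $H^{-1}$ estimate}

\begin{lemma}\label{L-H}
There is $\varphi_0>0$, depending only on $d,\lambda,\omega_0$, such that $\Av\rho^2\simeq0$ for $\varphi\le\varphi_0$.
\end{lemma}

\noindent{\bf Proof.} Set $m(i)=\tr(Y[1_{\{i\}}])$ for $i\in\cI^\circ$ and $m=0$ elsewhere. Then $|m|\le C$. In the bulk $\tr[1_{\{i\}}]=\tr E_i\to2$, so Lemma~\ref{L-block} gives
\begin{equation}\label{mrho}
\Av(m-2\rho)^2\simeq0 .
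\end{equation}
Let $f$ solve $-N^2\Delta f=m$ on $\cI^\circ$, with $f=0$ outside $\cI^\circ$. Odd reflection turns this into an equation on a discrete torus with sides comparable to $N$. Fourier series give
\begin{equation}\label{ell}
\Av f^2+\Av|N\nabla f|^2\le C\Av m^2,
\end{equation}
and the same bound for the second differences in the definition of regularity. The gradient of the heat kernel of this torus at time $s$ has $\ell^1$ norm at most $Cs^{-1/2}\e^{-s/(CN^2)}$. Integration over $s$ gives $N|\nabla f|\le C\|m\|_\infty$. Thus $f$ is regular, with a deterministic constant.

Consider
$$
\Phi_2(W)=\frac12\sum_im(i)f(i)=\frac{|m|_{-1}^2}{2N^2},\qquad|m|_{-1}=\sup_h\sum_ih(i)m(i),
$$
where $h$ runs over the functions supported in $\cI^\circ$ with $\sum|\nabla h|^2\le1$. Clearly $|\Phi_2|\le CN^d$. Since $\Phi_2$ is quadratic in $m$,
\begin{equation}\label{Phi2}
\partial_i\Phi_2=\sum_jf(j)\partial_im(j)+\frac{|\partial_im|^2_{-1}}{2N^2},\qquad
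\cG\Phi_2=\sum_jf(j)\,\cG m(j)+\lambda\sum_i\frac{|\partial_im|_{-1}^2}{2N^2}.
\end{equation}

{\sl The jumps.} Let $G_i=(W+A+\partial_iA)^{-1}$, so that $\|G_i-G\|_1\le C/N$. For $h$ supported in $\cI^\circ$ we have $\sum hm=\tr(Y[h])$, and~\eqref{G0} gives
\begin{equation}\label{dm}
\sum_jh(j)\partial_im(j)=\tr\bigl((G_i-G)[h]\bigr)+\tr(G_i\,\partial_i[h]).
\end{equation}
For a matrix $Z$ put
$$
o_i(Z)=\sum_k\bigl(|(p_i,Z\nabla_kq(i))|+|(p_i,Z\nabla^-_kq(i))|\bigr).
$$
Momenta are orthogonal to positions, so Lemma~\ref{L-block} gives $\Av o_i(G)^2\simeq0$ and $\Av o_i(K)^2\simeq0$.

If $\sum|\nabla h|^2\le1$, then $|\nabla h|\le1$ and $|h|\le\sqrt N$. Hence~\eqref{dm}, \eqref{jump} and~\eqref{norms} give $|\partial_im|_{-1}\le C(o_i(G)+N^{-1/2})$, and therefore
\begin{equation}\label{ito}
\Av|\partial_im|^2_{-1}\simeq0 .
\end{equation}
For $h=f$ we expand the resolvent in~\eqref{dm} to second order:
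\begin{equation}\label{expand}
\begin{split}
\sum_jf(j)\partial_im(j)={}&\tr(G\,\partial_i[f])-\tr(K\,\partial_iA)\\
&+\tr(K\,\partial_iA\,G\,\partial_iA)-\tr(G\,\partial_iA\,G\,\partial_i[f])+O(N^{-3}).
\end{split}
\end{equation}
Hence $N|\partial_i\Phi_2|\le C(o_i(G)+o_i(K)+1/N)$. By Lemma~\ref{L-ent}~(1),
\begin{equation}\label{stat}
N^{2-d}\langle\cG\Phi_2\rangle\to0 .
\end{equation}

{\sl The drift.} Since $[f]\Gamma=0$, Eq.~\eqref{G1} shows that $\cG_1$ does not contribute to~\eqref{Phi2}. By~\eqref{G0}, \eqref{ito} and~\eqref{expand},
$$
N^{2-d}\cG\Phi_2\simeq N^{2-d}\Bigl(\tr(G\,\cL[f])-\tr(K\cL A)+\lambda\sum_i\bigl(\tr(K\partial_iA\,G\,\partial_iA)-\tr(G\,\partial_iA\,G\,\partial_i[f])\bigr)\Bigr).
$$
Insert~\eqref{r1}--\eqref{r4} and~\eqref{mrho}, and write $g=\rho+1/(2a)$. The terms which do not contain $\rho$ cancel, and we are left with
$$
N^{2-d}\cG\Phi_2\simeq-4\kappa\Av\rho^2-8\kappa\varphi\Av\bigl((ag+\tfrac12)\rho\,N\nabla_1f\bigr)+16\kappa\varphi^2\Av(a^2k\rho).
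$$
Here $0\le g\le1$ and $a\le\e^2$. By~\eqref{norms}, $\Av k^2\le N^{-d}\|[f]\|_2^2\le C\Av f^2$. Taking the mean and using~\eqref{mrho}, \eqref{ell} and~\eqref{stat}, we obtain
$$
4\langle\Av\rho^2\rangle\le C_1\varphi\langle\Av\rho^2\rangle+o(1),
$$
where $C_1$ depends only on $d,\lambda,\omega_0$. We may take $\varphi_0=\min(1,1/C_1)$.\hfill$\square$

\subsubsection{Proof of Proposition~\ref{P-key}}

By~\eqref{G0},
$$
\partial_i\Phi_0=\tr(G\,\partial_iA)-\tfrac12\tr(G\,\partial_iA\,G\,\partial_iA)+O(N^{-3}).
$$
Thus $N|\partial_i\Phi_0|\le C(o_i(G)+1/N)$, and Lemma~\ref{L-ent}~(1) gives $N^{2-d}\langle\cG\Phi_0\rangle\to0$. We apply~\eqref{r1} and~\eqref{r3} with $f=a$. By Lemma~\ref{L-H},
$$
N^{2-d}\cG_0\Phi_0\simeq4\kappa\varphi^2-8\kappa\varphi^2\Av(a^2g^2)\simeq2\kappa\varphi^2 .
$$
By~\eqref{G1}, $N^{2-d}\langle\cG_1\Phi_0\rangle=2v_N^{-1}\widehat\bE\log c_t$. The proposition follows.\hfill$\square$

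\subsection{Proof of Theorem~\ref{T-bimodal}}

Set $S(h)=\frac12\tr(\cT_th(\cT_t))$. For $z<1$ the function $h_z(\tau)=-\tau^{-1}\log(1-z\tau)$ is continuous on $[0,1]$. By Proposition~\ref{P-Ric}~(1) and~(3),
\begin{equation}\label{cS}
\log c_t=S(h_{z(\alpha)})+O(N^d)
\end{equation}
for any temperatures and any $\alpha\in\fI$, uniformly in $t$ and in the flips.

Let $\varsigma(\d\tau)=\kappa\,\d\tau/(2\sqrt{1-\tau})$ on $[0,1]$. The beta integral and the Taylor series of $\arcsin^2$ give
\begin{equation}\label{series}
\varsigma(h_z)=\sum_{m\ge1}\frac{z^m}m\,\varsigma(\tau^{m-1})=\kappa\sum_{m\ge1}\frac{(4z)^m}{2m^2\binom{2m}m}=\kappa\arcsin^2\sqrt z
\end{equation}
for $|z|<1$. By analyticity, the two outer expressions agree for all $z<1$.

{\sl Admissible laws.} Given an admissible sequence, define positive measures on $[0,1]$ by $\varsigma_N(h)=\widehat\bE S(h)/v_N$. By Proposition~\ref{P-key} and~\eqref{cS}, $\varsigma_N(h_z)\to\varsigma(h_z)$ for $-\sinh^2\varphi_0\le z<0$. For such $z$ one has $h_z\le-\log(1-z)<0$, so the masses of the $\varsigma_N$ are bounded. By the expansion in~\eqref{series}, every weak limit point has the same moments as $\varsigma$. Hence
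\begin{equation}\label{weak}
v_N^{-1}\widehat\bE S(h)\to\varsigma(h)\quad\text{for every continuous $h$ and every admissible sequence.}
\end{equation}

{\sl An a priori bound.} Take the parameters~\eqref{param} with $\varphi=1$, and let $\mathcal M$ be the compensated sum of the jumps of $\Phi_0$. By~\eqref{G1} and~\eqref{apriori}, $|\log c_t|\le Cv_N+|\mathcal M|$. By~\eqref{cS}, $\tr\cT_t\le C(v_N+|\mathcal M|)$. So~\eqref{expmart} shows that $\log\bE\,\e^{\sigma\tr\cT_t}=O(v_N)$ for every $\sigma>0$. With Jensen's inequality, this gives $|\log\bE\,\e^{S(h)}|=O(v_N)$ for every continuous $h$.

{\sl Conclusion.} Write $S=S(h)$ and let $\d\widehat\bP=\e^S\d\bP/\bE\,\e^S$. By Jensen's inequality,
$$
\Ent(\widehat\bP|\bP)=\widehat\bE S-\log\bE\,\e^S\le\log\bE\,\e^{2S}-2\log\bE\,\e^S=O(v_N).
$$
Thus $\widehat\bP$ is admissible, and so is $\bP$ itself. Since $\bE S\le\log\bE\,\e^S\le\widehat\bE S$, the theorem follows from~\eqref{weak}.\hfill$\square$

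\subsection{Proof of Theorem~\ref{T-main}}

\paragraph{(1)} By Proposition~\ref{P-Ric}~(1) and~(2), the ratio $\EE_{\nu_N}[\e^{\alpha Q_t}]/\bE c_t$ lies between $1$ and $\nu_N(\e^{-\alpha H})$. The logarithm of the latter is $O(N^d)$. For $\alpha<0$ this is Assumption~(I). For $\alpha\ge0$ it follows from Jensen's inequality, since (I) implies $\nu_N(H)\le CN^d$. By~\eqref{cS},
$$
\log\EE_{\nu_N}[\e^{\alpha Q_t}]=\log\bE\,\e^{S(h_{z(\alpha)})}+O(N^d).
$$
Theorem~\ref{T-bimodal} and~\eqref{series} give the result.

\paragraph{(2)} Fix $N$. By the above we may start the process at $0$. By Proposition~\ref{P-Ric}, $\EE_x[\e^{\alpha Q_t}]\le\EE_0[\e^{\alpha Q_t}]$ for all $x$ if $\alpha\ge0$, and the reverse inequality holds if $\alpha\le0$. By the Markov property, $t\mapsto\log\EE_0[\e^{\alpha Q_t}]$ is therefore subadditive or superadditive. It is $O(t)$ by~\eqref{c}, so $e_N(\alpha)$ exists. Choose $t_N\ge N^3$ so large that the limit is attained up to $N^{d-3}$, and apply Part~(1).

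\paragraph{(3)} We use the following form of the G\"artner--Ellis theorem~\cite[Section~2.3]{DZ}. Suppose that the scaled cumulant generating functions converge, on an open interval containing $0$, to a differentiable function whose derivative maps this interval onto $\rr$. Then the large deviation principle holds on $\rr$, and the rate function is the Legendre transform of the limit over that interval.

Write $z(\alpha)=\sin^2\phi$, with $\phi\in[0,\pi/2[$ or $\phi$ imaginary. The function $e=\kappa\phi^2$ is analytic on $\fI$, and
\begin{equation}\label{eprime}
e'(\alpha)=\kappa\,\frac{2\phi}{\sin2\phi}\,z'(\alpha).
\end{equation}
At the endpoints of $\fI$ we have $\phi\to\pi/2$ and $z'\to\pm(\vt_1+\vt_2)$. Hence $e'(\fI)=\rr$.

\paragraph{(4)} This is Lemma~\ref{L-var}.\hfill$\square$

\appendix
\section{Appendix: Comparison and Legendre duality}

For completeness we prove two known facts.

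\begin{lemma}\label{L-comp}
Let $\cR(X)=XPX+XL+L^*X+P'$ with $P,P'$ symmetric, and let $X_s$ be a symmetric solution of $\dot X=\cR(X)$. If $X_0\le y$ and $\cR(yI)\le0$ for some real $y$, then $X_s\le y$ for $s\ge0$, as long as the solution exists. The same holds with the three matrix inequalities reversed.
\end{lemma}

\noindent{\bf Proof.} The matrix $D=y-X$ solves $\dot D=DS+S^*D-\cR(yI)$, where $S=L+\frac12P(y+X)$. Variation of constants shows that $D$ keeps its sign.\hfill$\square$

\begin{lemma}[\cite{BD,ILW}]\label{L-var}
The right-hand side of~\eqref{BD} equals $\sup_{\alpha\in\fI}(\alpha j-e(\alpha))$.
\end{lemma}

\noindent{\bf Proof.} By scaling we may take $\kappa=1$. The function $e$ is convex, being a limit of convex functions. Choose $\alpha$ with $j=e'(\alpha)$, so that the supremum equals $\alpha j-\phi^2$. In terms of $y=\log\vt$, the functional in~\eqref{BD} is
$$
\frac j2\bigl(\vt_1^{-1}-\vt_2^{-1}\bigr)+\frac14\int_0^1\bigl(j^2\e^{-2y}+y'^2\bigr)\d u .
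$$
It is convex in $y$. Any solution of $y''=-j^2\e^{-2y}$ with the right boundary values is therefore a minimizer. Consider the positive function
$$
\vt(u)=\frac{\vt_1\sin(2\phi(1-u))+\vt_2\sin(2\phi u)}{\sin2\phi},
$$
understood as a limit if $\phi=0$. Since $z'(\alpha)^2=\vt_1^2+\vt_2^2-2\vt_1\vt_2\cos2\phi$, Eq.~\eqref{eprime} gives $\vt'^2+4\phi^2\vt^2=j^2$. Hence $y''=-j^2\e^{-2y}$ and $y'^2=j^2\e^{-2y}-4\phi^2$. The integral term is then
$$
\frac{y'(0)-y'(1)}2-\phi^2=\frac{jz'(\alpha)}{2\vt_1\vt_2}-\phi^2=\frac j2\bigl(\vt_2^{-1}-\vt_1^{-1}\bigr)+\alpha j-\phi^2 .
$$
The minimum is thus $\alpha j-\phi^2$.\hfill$\square$

\begin{thebibliography}{BDGJL}\small
\bibitem[ABDS]{ABDS} Akkermans, E., Bodineau, T., Derrida, B., Shpielberg, O.: Universal current fluctuations in the symmetric exclusion process and other diffusive systems. EPL {\bf103} (2013).
\bibitem[BD]{BD} Bodineau, T., Derrida, B.: Current fluctuations in nonequilibrium diffusive systems: an additivity principle. Phys. Rev. Lett. {\bf92} (2004).
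\bibitem[BDGJL]{BDGJL} Bertini, L., De Sole, A., Gabrielli, D., Jona-Lasinio, G., Landim, C.: Non equilibrium current fluctuations in stochastic lattice gases. J. Stat. Phys. {\bf123} (2006).
\bibitem[BGL]{BGL} Bertini, L., Gabrielli, D., Lebowitz, J.L.: Large deviations for a stochastic model of heat flow. J. Stat. Phys. {\bf121} (2005).
\bibitem[BJ]{BJ} Bernard, D., Jin, T.: Open quantum symmetric simple exclusion process. Phys. Rev. Lett. {\bf123} (2019).
\bibitem[BKLL]{BKLL} Bernardin, C., Kannan, V., Lebowitz, J.L., Lukkarinen, J.: Harmonic systems with bulk noises. J. Stat. Phys. {\bf146} (2012).
\bibitem[BLL]{BLL} Bonetto, F., Lebowitz, J.L., Lukkarinen, J.: Fourier's law for a harmonic crystal with self-consistent stochastic reservoirs. J. Stat. Phys. {\bf116} (2004).
\bibitem[BO]{BO} Bernardin, C., Olla, S.: Transport properties of a chain of anharmonic oscillators with random flip of velocities. J. Stat. Phys. {\bf145} (2011).
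\bibitem[CRD]{CRD} Costa, J., Ribeiro, P., De Luca, A.: Emergence of universality in transport of noisy free fermions. Preprint (2025).
\bibitem[CY]{CY} Chang, C.-C., Yau, H.-T.: Fluctuations of one dimensional Ginzburg--Landau models in nonequilibrium. Commun. Math. Phys. {\bf145} (1992).
\bibitem[DDR]{DDR} Derrida, B., Dou\c cot, B., Roche, P.-E.: Current fluctuations in the one-dimensional symmetric exclusion process with open boundaries. J. Stat. Phys. {\bf115} (2004).
\bibitem[DHP]{DHP} Damak, M., Hammami, M., Pillet, C.-A.: A detailed fluctuation theorem for heat fluxes in harmonic networks out of thermal equilibrium. arXiv:1905.03536.
\bibitem[Do]{Do} Dorokhov, O.N.: On the coexistence of localized and extended electronic states in the metallic phase. Solid State Commun. {\bf51} (1984).
\bibitem[DVL]{DVL} Dhar, A., Venkateshan, K., Lebowitz, J.L.: Heat conduction in disordered harmonic lattices with energy-conserving noise. Phys. Rev. E {\bf83} (2011).
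\bibitem[DZ]{DZ} Dembo, A., Zeitouni, O.: {\sl Large Deviations Techniques and Applications.} Second edition, Springer, 1998.
\bibitem[FFL]{FFL} Fritz, J., Funaki, T., Lebowitz, J.L.: Stationary states of random Hamiltonian systems. Probab. Theory Relat. Fields {\bf99} (1994).
\bibitem[HG]{HG} Hurtado, P.I., Garrido, P.L.: Test of the additivity principle for current fluctuations in a model of heat conduction. Phys. Rev. Lett. {\bf102} (2009).
\bibitem[ILW]{ILW} Imparato, A., Lecomte, V., van Wijland, F.: Equilibriumlike fluctuations in some boundary-driven open diffusive systems. Phys. Rev. E {\bf80} (2009).
\bibitem[JPS]{JPS} Jak\v si\'c, V., Pillet, C.-A., Shirikyan, A.: Entropic fluctuations in thermally driven harmonic networks. J. Stat. Phys. {\bf166} (2017); arXiv:1606.01498.
\bibitem[KLO]{KLO} Komorowski, T., Lebowitz, J.L., Olla, S.: Heat flow in a periodically forced, thermostatted chain. Commun. Math. Phys. {\bf400} (2023).
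\bibitem[KOS]{KOS} Komorowski, T., Olla, S., Simon, M.: The hydrodynamic limit for the energy transport in a stochastically perturbed harmonic chain of oscillators. arXiv:2609.11229.
\bibitem[KSD]{KSD} Kundu, A., Sabhapandit, S., Dhar, A.: Large deviations of heat flow in harmonic chains. J. Stat. Mech. (2011); arXiv:1101.3669.
\bibitem[Na]{Na} Nazarov, Yu.V.: Limits of universality in disordered conductors. Phys. Rev. Lett. {\bf73} (1994).
\bibitem[SD]{SD} Saito, K., Dhar, A.: Additivity principle in high-dimensional deterministic systems. Phys. Rev. Lett. {\bf107} (2011).
\bibitem[Si]{Si} Simon, M.: Hydrodynamic limit for the velocity-flip model. Stochastic Process. Appl. {\bf123} (2013).
\end{thebibliography}

\end{document}
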